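# Unique continuation and strong comparison across the critical set of the $p$-Laplacian

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $1<p<\infty$ and $n\ge2$. We prove that two solutions of $\Delta_pu=f(x,u)$ that agree on a set of positive measure agree everywhere, provided $f$ is locally Lipschitz and does not vanish at the critical points of one of them. The critical set may disconnect the domain. Under the same hypothesis we prove the strong comparison principle for every $p>1$, settling the open range $1<p\le 3/2$. As an application, the principal eigenvalue and the flux on an arbitrarily small boundary patch determine a bounded measurable Robin coefficient, for all $p$ and $n$.

## 1. Introduction

Throughout, $\Omega\subset\mathbb R^n$ is open and connected, $n\ge2$, $1<p<\infty$ and $p'=p/(p-1)$. Put $F(z)=|z|^{p-2}z$ and $\Delta_pu=\operatorname{div}F(\nabla u)$. We consider continuous weak solutions in $W^{1,p}_{\rm loc}(\Omega)$ of
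$$\Delta_pu=f(x,u).\tag{1}$$
Here $f$ is locally Lipschitz on $\Omega\times I$, and $I$ is an open interval containing the values of the solutions. Solutions are $C^1$. The equation degenerates on the critical set $Z(u)=\{\nabla u=0\}$. Our only structural hypothesis is
$$\Delta_pu\ne0\quad\text{at every point of }Z(u).\tag{N}$$
It holds for the torsion function, for positive eigenfunctions with positive eigenvalue, and for positive solutions of Lane–Emden equations. It allows $Z(u)$ to contain a separating hypersurface, as happens for the first eigenfunction of an annulus.

### Previously known results

*Unique continuation.* For $p$-harmonic functions, unique continuation holds in the plane [Man] and is open for $n\ge3$, $p\neq2$ [GM, Me]. Mercuri [Me] recently treated planar and axially symmetric solutions of equations with lower-order terms, comparing one solution with zero. For two solutions, the linear theory applies where the gradient does not vanish [GM]. This suffices if $\Omega\setminus Z(u)$ is connected, as it is for the Dirichlet problem with positive source and connected boundary [DS1]. To my knowledge, no earlier result for general solutions crosses a separating critical set when $p\ne2$.

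*Strong comparison.* For positive Lipschitz sources, Damascelli and Sciunzi [DS2] proved the strong comparison principle and the linearized strong maximum principle when $p>\frac{2n+2}{n+2}$. Le [Le] recently extended both to $p>3/2$. That paper lists $1<p\le3/2$ as open. It also shows that the weight $|\nabla u|^{p-2}$, on which these proofs rest, need not be integrable in that range.

*The inverse Robin spectral problem.* Uniqueness for $p=2$ is due to Santacesaria and Yachimura [SY]. Bozorgnia and Eshkobilov [BE] proved uniqueness for ordered coefficients. For general positive $C^1$ coefficients and $p>2$, they proved it assuming that the critical sets do not disconnect $\Omega$, and they showed that this assumption can fail. The general case $p<2$ was not covered.

### New results

**Theorem A (unique continuation).** *Let $u,v$ solve (1), and let $u$ satisfy (N). If $u=v$ on a set of positive measure, then $u\equiv v$.*

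**Theorem B (strong comparison).** *Let $u,v\in C(\Omega)\cap W^{1,p}_{\rm loc}(\Omega)$ and $\Lambda\in\mathbb R$ satisfy*
$$u\le v,\qquad -\Delta_pu+\Lambda u\le-\Delta_pv+\Lambda v\quad\text{weakly in }\Omega.$$
*Suppose that one of $u,v$ has a locally Lipschitz $p$-Laplacian and satisfies (N). Then either $u<v$ in $\Omega$ or $u\equiv v$.*

**Theorem C (strict monotonicity).** *Let $u$ solve (1) with $f=f(u)$ and satisfy (N). If $\partial_eu\ge0$ for a unit vector $e$, then either $\partial_eu>0$ in $\Omega$ or $\partial_eu\equiv0$.*

Hypothesis (N) cannot be dropped. For $p>2$ and a suitable $c>0$, both $0$ and $c(x_n)_+^{p/(p-2)}$ solve $\Delta_pu=u$, and all three conclusions fail.

For the inverse problem, let $\Omega$ be bounded and Lipschitz. Let $\Gamma_D$ and $\gamma$ be disjoint, nonempty, relatively open sets covering $\partial\Omega$ up to a null set. For $0\le h\in L^\infty(\gamma)$ put
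$$\lambda(h)=\min\Big\{\int_\Omega|\nabla u|^p+\int_\gamma h|u|^p:\ u\in W^{1,p}(\Omega),\ u|_{\Gamma_D}=0,\ \|u\|_{L^p(\Omega)}=1\Big\}>0.$$
It is standard that there is a unique positive minimizer $u_h$ and that it is bounded (see [BE, §2]). Fix a nonempty relatively open patch $\Gamma\subset\Gamma_D$ of class $C^{1,\alpha}$. Let $J_h$ be the outer normal component of $F(\nabla u_h)$ on $\Gamma$.

**Theorem D (inverse Robin problem).** *If $\lambda(h_1)=\lambda(h_2)$ and $J_{h_1}=J_{h_2}$, then $h_1=h_2$ a.e. on $\gamma$.*

*Moreover, suppose that $h_j\ge0$ is bounded in $L^\infty(\gamma)$, $\lambda(h_j)\to\lambda(h)$, and $J_{h_j}\to J_h$ as distributions. Then $h_j\to h$ in the weak-star topology.*

We obtain no rate of stability, and the $p$-harmonic case $f\equiv0$ remains open.

### Method

If Theorem A failed, the boundary of the interior of $\{u=v\}$ would be a separating set of critical points. We show that, near a suitable point, such a set is a nearly flat Lipschitz graph and the solutions are nearly one-dimensional at every scale (§§3–4). A Carleman estimate then crosses the graph (§§5–6). Theorem A reduces strong comparison to contact sets consisting of critical points, and these are excluded by doubling variables (§7).

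Several tools are adapted from elsewhere: the Sternberg–Zumbrun identity [SZ], De Giorgi's iteration, and the cones of monotonicity of the obstacle problem [C2]. The Carleman estimate is in the spirit of Mazzeo's unique continuation at infinity [Maz]. The doubling argument draws on [IL] and on Caffarelli's sup-convolutions with variable radius [C1].

## 2. Standard facts

**(F1)** Bounded solutions with bounded $p$-Laplacian satisfy interior $C^{1,\alpha}$ estimates [Di, To]. Together with the Harnack inequality [Se], this gives, for $z\ge0$ in $B_{2r}(y)$,
$$\sup_{B_r(y)}(z+r|\nabla z|)\le C\big(z(y)+r^{p'}\|\Delta_pz\|_\infty^{1/(p-1)}\big).$$

**(F2)** If $\Delta_pu$ is locally Lipschitz, then $u\in C^2$ off $Z(u)$. If $u_j\to u$ in $C^1$ and $\Delta_pu_j$ is bounded in Lipschitz norm, then $u_j\to u$ in $C^2_{\rm loc}$ off $Z(u)$. This is Schauder theory [GT].

**(F3)** Let $B$ be a ball, $v\in C^1(\overline B)$ and $\Delta_pv\le-c<0$. Then $v$ does not attain its minimum over $\overline B$ at a point where $\nabla v=0$. This follows from the strong minimum principle and Hopf's lemma [V].

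**(F4)** If $u,v$ solve (1) and the segment $[\nabla v,\nabla u]$ avoids $0$, then $w=u-v$ satisfies
$$\operatorname{div}(\bar A\nabla w)=cw,\qquad \bar A=\int_0^1DF(\nabla v+s\nabla w)\,ds,\tag{2}$$
with $c$ locally bounded. Near a point $x_0$ where $\nabla u=\nabla v\ne0$, the matrix $\bar A$ is $C^1$ and uniformly elliptic. Hence $w\equiv0$ near $x_0$ in either of two cases:

- (a) $\{w=0\}$ has positive measure in every neighbourhood of $x_0$ [GL, dFG];
- (b) $w\le0$ and $w(x_0)=0$ [GT].

We also use that a relatively closed $\mathcal H^{n-1}$-null set cannot disconnect $\Omega$ (see [BE, §4.4]).

## 3. Integral estimates and blow-ups

In this section $\Delta_pu=g$ with $g$ locally Lipschitz. Write $Z=Z(u)$, $q=|\nabla u|$ and $X=F(\nabla u)$. Off $Z$, put
$$\nu=\nabla u/q,\qquad A=DF(\nabla u)=q^{p-2}\big(I+(p-2)\nu\otimes\nu\big),\qquad L=\operatorname{div}(A\nabla\,\cdot\,).$$
There we have
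$$|\nabla X|^2=\big|\nabla|X|\big|^2+|X|^2|\nabla\nu|^2,\qquad |g|\le\sqrt n\,|\nabla X|.\tag{3}$$
Differentiating the equation gives $L\partial_ku=\partial_kg$ off $Z$. Since $\nabla q=\sum_k\nu_k\nabla\partial_ku$ and $\sum_k\nu_k\nabla\nu_k=0$, it follows that
$$Lq=Q+\nu\cdot\nabla g,\qquad Q:=q\sum_kA\nabla\nu_k\cdot\nabla\nu_k\ge c|X||\nabla\nu|^2.\tag{4}$$

**Lemma 1.** *Let $U$ be a union of components of $\Omega\setminus Z$. Let $\xi\in\mathbb R^n$ with $|\xi|\le2$, and put $\kappa=1-\xi\cdot\nu$ and $S=U\cap\{\kappa>0\}$. For $\eta\in C_c^1(\Omega)$,*
$$\int_S\eta^2\kappa^{p+1}|\nabla X|^2\le C(n,p)\int_S\big(|X|^2|\nabla\eta|^2+\eta^2|X||\nabla g|\big).\tag{5}$$
*Moreover, $X\in W^{1,2}_{\rm loc}(\Omega)$, $g=0$ a.e. on $Z$, and $|X||\nabla\nu|^2\mathbf 1_{\Omega\setminus Z}\in L^1_{\rm loc}(\Omega)$.*

The assertions in the last sentence are essentially known [DS1, Lo]. What matters below is the restriction to $S$ in (5).

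*Proof.* The function $H=q\kappa=q-\xi\cdot\nabla u$ satisfies $H\le3q$ and $LH=Q+(\nu-\xi)\cdot\nabla g$. For $t>0$, the function $\eta^2(H_+^{p-1}-t)_+\mathbf 1_U$ is Lipschitz with compact support in $U$. Test with it, absorb the cross term by Cauchy–Schwarz, and let $t\downarrow0$. This bounds
$$\int_S\eta^2q^{2p-4}\big(\kappa^{p-2}|\nabla H|^2+\kappa^{p-1}q^2|\nabla\nu|^2\big)$$
by the right side of (5). Since $\kappa\le3$ and $\kappa\nabla q=\nabla H+q\nabla(\xi\cdot\nu)$, the integrand is at least $c\eta^2\kappa^{p+1}|\nabla X|^2$. This proves (5).

Take $\xi=0$ and $U=\Omega\setminus Z$. Then the fields $(1-t/|X|)_+X$ are bounded in $W^{1,2}_{\rm loc}$, so $X\in W^{1,2}_{\rm loc}$. Hence $g=\operatorname{div}X=0$ a.e. on $\{X=0\}$.

Finally, test (4) with $\eta\min\{(q/t-1)_+,1\}$, where $\eta\ge0$. The term containing the derivative of the truncation has a favourable sign. Letting $t\downarrow0$ gives
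$$\int_{\Omega\setminus Z}\eta Q\le C\int|\nabla X||\nabla\eta|+\int\eta|\nabla g|<\infty.\qquad\square$$

Call $x_0\in Z$ *good* if
$$r^{1-n}\int_{B_r(x_0)\setminus Z}|X||\nabla\nu|^2\to0\qquad\text{as }r\to0.$$
The integrand is locally integrable, so $\mathcal H^{n-1}$-almost every point of $Z$ is good [EG, §2.4.3].

**Lemma 2.** *Let $x_0$ be good and $g(x_0)=1$. Every sequence $r_j\downarrow0$ has a subsequence along which*
$$r_j^{-p'}\big(u(x_0+r_jx)-u(x_0)\big)\to|x\cdot e|^{p'}/p'\quad\text{in }C^1_{\rm loc}(\mathbb R^n)$$
*for some unit vector $e$.*

*Proof.* For $r_j\to0$ and $M_j\ge r_j$, consider
$$u_j(x)=\frac{u(x_0+r_jx)-u(x_0)}{r_jM_j^{1/(p-1)}}.$$
Then $X_j(x)=X(x_0+r_jx)/M_j$ and $\Delta_pu_j=(r_j/M_j)\,g(x_0+r_jx)$. Since $x_0$ is good, the integral of $|X_j||\nabla\nu_j|^2$ over $B_R\setminus Z(u_j)$ tends to $0$ for every $R$.

Suppose the $X_j$ are locally uniformly bounded. By (F1) and (F2), a subsequence converges to an entire solution with constant $p$-Laplacian $g_0$. Its field $X_\infty$ vanishes at $0$ and has constant direction on each component $O$ of $\{X_\infty\ne0\}$. Call this direction $e$. Symmetry of the Hessian shows that $\nabla|X_\infty|$ is parallel to $e$. The equation then gives
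$$X_\infty=(g_0\,x\cdot e+b)e\quad\text{in }O\tag{6}$$
for a constant $b$.

Let $M(r)=\max_{\overline B_r(x_0)}|X|$. We claim that $M(r)=O(r)$. Otherwise fix a small $r_0$, let $r_j$ maximize $M(r)/r$ on $[1/j,r_0]$, and take $M_j=M(r_j)$. Then $r_j/M_j\to0$, and $|X_j|\le R$ in $B_R$ for $1\le R\le r_0/r_j$. The limit has $g_0=0$ and $\max_{\overline B_1}|X_\infty|=1$. By (6) and continuity, $X_\infty$ is a nonzero constant. This contradicts $X_\infty(0)=0$.

For the given sequence we may therefore take $M_j=r_j$, so that $g_0=1$. By (6), $O$ is open and relatively closed in the half-space $\{x\cdot e+b>0\}$, so it equals that half-space. The set $\{X_\infty\ne0\}$ is dense, because $\operatorname{div}X_\infty=1$. It therefore consists of two complementary half-spaces, whose common boundary contains $0$. Thus $X_\infty=(x\cdot e)e$. $\square$

The next lemma turns smallness of an integral into a pointwise bound on the direction of the gradient, valid up to the critical set.

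**Lemma 3.** *For $0<\delta\le1/4$ there is $\varepsilon_0(n,p,\delta)>0$ with the following property. Suppose $|g|\ge1/2$, $|\nabla g|\le1$ and $|X|\le2$ in $B_1$. Let $U$ be a union of components of $B_1\setminus Z$, and let $|e|=1$. If*
$$\int_{U\cap\{\nu\cdot e<1-\delta\}}|X|\le\varepsilon_0,$$
*then $\nu\cdot e\ge1-2\delta$ in $U\cap B_{1/2}$.*

*Proof.* Put $\lambda_k=1-2\delta+2^{-k}\delta$, $r_k=\frac12+2^{-k-1}$, and
$$S_k=U\cap B_{r_k}\cap\{\nu\cdot e<\lambda_k\},\qquad Y_k=\int_{S_k}|X|.$$
Apply (5) with $\xi=e/\lambda_k$ and a cutoff between $B_{r_{k+1}}$ and $B_{r_k}$. On $S_{k+1}$ we have $\kappa\ge2^{-k-1}\delta$, so
$$\int_{S_{k+1}}|\nabla X|^2\le C^{k+1}Y_k,\qquad C=C(n,p,\delta).$$
By (3), $|\nabla X|\ge1/(2\sqrt n)$. Hence
$$|S_{k+1}|+\int_{S_{k+1}}\big(|\nabla X|+|X|\big)\le C^{k+1}Y_k.\tag{7}$$

Let $\phi=\eta\,\chi(\nu\cdot e)\,|X|\,\mathbf 1_U$. Here $\eta$ is a cutoff between $B_{r_{k+2}}$ and $B_{r_{k+1}}$, and $\chi$ equals $1$ below $\lambda_{k+2}$, equals $0$ above $\lambda_{k+1}$, and is linear in between. The truncations $(\phi-t)_+$ have compact support in $U$. Letting $t\downarrow0$ shows that $\phi\in W_0^{1,1}(B_1)$, with
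$$|\nabla\phi|\le C^{k+1}(|\nabla X|+|X|)\mathbf 1_{S_{k+1}}.$$
The Hölder and Sobolev inequalities and (7) give
$$Y_{k+2}\le\int\phi\le C|S_{k+1}|^{1/n}\int|\nabla\phi|\le C^{k+1}Y_k^{1+1/n}.$$
If $Y_0$ is small, then $Y_{2k}\to0$. The set $U\cap B_{1/2}\cap\{\nu\cdot e<1-2\delta\}$ is open and $|X|>0$ on it, so it is empty. $\square$

## 4. Separating critical sets

Write $x=(x',x_n)$ and $u_*(x)=|x_n|^{p'}/p'$. Let $K=\{|x'|<\sigma,\ |x_n|<\sigma\}$, with $\sigma=1/200$.

**Proposition 4.** *Suppose that $u_j\to u_*$ in $C^1(\overline B_1)$ and $\Delta_pu_j\to1$ in $W^{1,\infty}(B_1)$. Suppose also that $B_1\setminus Z(u_j)$ is the disjoint union of two open sets $U_j^\pm$, both meeting $B_{1/2}$. Then the following hold for large $j$.*

1. *The set $Z(u_j)\cap K$ is a graph $\{x_n=\varphi_j(x')\}$ over $\{|x'|<\sigma\}$, and $\|\varphi_j\|_{W^{1,\infty}}\to0$.*
2. *One side of the graph in $K$ lies in $U_j^+$, and the other lies in $U_j^-$.*
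3. *With $d=x_n-\varphi_j(x')$ and $V_j=d^{-1/(p-1)}\nabla u_j$,*
$$\big\||V_j-e_n|+d|\nabla V_j|\big\|_{L^\infty(K\cap\{d>0\})}\to0.$$

*Proof.* **Step 1: the direction of the gradient.** Fix $\delta\in(0,1/4]$, and then $t>0$ small compared with $\varepsilon_0(n,p,\delta)$. For large $j$, the caps $B_1\cap\{\pm x_n>t\}$ contain no critical points, and $\pm\nu_j\cdot e_n>1-\delta$ on them. In the remaining strip, $|X_j|\le2t$.

Each cap lies in one of the sets $U_j^\pm$. Label these sets so that the upper cap lies in $U_j^+$. If the lower cap did too, then $U_j^-$ would lie in the strip. Lemma 3, applied with both $e_n$ and $-e_n$, would give $U_j^-\cap B_{1/2}=\emptyset$. So the lower cap lies in $U_j^-$.

Lemma 3 now applies to $U_j^\pm$ with $e=\pm e_n$. Since $\delta$ was arbitrary,
$$|\nabla'u_j|\le\delta_j|\partial_nu_j|\quad\text{in }B_{1/2},\qquad\delta_j\to0.\tag{8}$$

**Step 2: the minimum on vertical lines.** For $|x'|<1/4$ let $m_j(x')=\min_{|s|\le1/4}u_j(x',s)$. All minimizers tend to $0$ uniformly as $j\to\infty$. At a minimizer $\partial_nu_j=0$, so $\nabla u_j=0$ by (8).

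Thus the Lipschitz function $m_j$ is touched from above, at every point, by a $C^1$ function whose gradient vanishes there. Hence $m_j$ is constant. Consequently $u_j\ge m_j$ in $\{|x'|<\frac14,\ |x_n|<\frac14\}$, and the set $T_j=K\cap\{u_j=m_j\}\subset Z(u_j)$ meets every vertical segment of $K$.

**Step 3: all smaller scales.** Take any $y_j\in T_j$ and $0<r_j\le1/40$, and put
$$\tilde u_j(x)=r_j^{-p'}\big(u_j(y_j+r_jx)-m_j\big).$$
These functions are nonnegative in $B_8$ and vanish at $0$. By (F1) they are precompact in $C^1(\overline B_2)$. By (8), every limit depends only on $x_n$. It has $p$-Laplacian $1$ and vanishes together with its gradient at $0$, so it equals $u_*$.

Therefore $\tilde u_j\to u_*$ in $C^1(\overline B_2)$, and in $C^2$ near $e_n$ by (F2). The convergence is uniform in the choice of $y_j$ and $r_j$.

For distinct points $y\in T_j$ and $z\in Z(u_j)\cap K$, take $r=|z-y|$. We obtain $|z_n-y_n|\le o(1)|z-y|$. Since $T_j$ meets every vertical segment, $Z(u_j)\cap K$ equals $T_j$ and is a graph as in assertion 1. Each side of the graph is connected and meets the corresponding cap, which gives assertion 2. Finally, take $y=(x',\varphi_j(x'))$ and $r=d(x)$, and evaluate the first and second derivatives of $\tilde u_j$ at $e_n$. Since $\nabla d=e_n+o(1)$, this gives assertion 3. $\square$

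## 5. A degenerate Cauchy problem

Let $A_0=DF(e_n)=\operatorname{diag}(1,\dots,1,p-1)$. The model operator $\operatorname{div}(x_n^{1-\beta}A_0\nabla\,\cdot\,)$ annihilates $1$ and $x_n^\beta$. We show that a solution which decays faster than both must vanish, even after rough perturbations of the operator and the boundary.

**Proposition 5.** *Let $0<\beta<k$. There is $\delta(n,p,\beta,k)>0$ with the following property. Let $\varphi$ be $\delta$-Lipschitz, $d=x_n-\varphi(x')$ and $O=\{|x'|<r,\ 0<d<r\}$. Let $M$ be a symmetric, locally Lipschitz matrix field on $O$ with*
$$|M-A_0|+d|\nabla M|\le\delta.$$
*Suppose that $w\in C^2(O)$ satisfies*
$$|\operatorname{div}(d^{1-\beta}M\nabla w)|\le\delta d^{-1-\beta}|w|,\qquad |w|+d|\nabla w|=O(d^k).$$
*Then $w=0$ in $O$ near the point $(0,\varphi(0))$.*

*Proof.* Constants below depend only on $n,p,\beta,k$.

**Step 1: flattening.** A dilation in $x'$ and multiplication by a constant turn $A_0$ into $I$. Extend $\varphi$ to $\mathbb R^{n-1}$ with the same Lipschitz constant, and let $\varphi_t$ be its mollification at scale $t$. The map $\Phi(x',t)=(x',t+\varphi_t(x'))$ is a diffeomorphism of $\{t>0\}$ onto $\{d>0\}$. It satisfies
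$$|D\Phi-I|+t|D^2\Phi|+\Big|\frac{d\circ\Phi}{t}-1\Big|+t\Big|\nabla\frac{d\circ\Phi}{t}\Big|\le C\delta.$$
After changing variables and rescaling, we may work in $\{|x'|<1,\ 0<t<1\}$, with $t=x_n$. There
$$|Pw|\le C\delta(|w|+t|\nabla w|),\qquad P=t^2\operatorname{div}(a\nabla\,\cdot\,)+(1-\beta)t\partial_t,\tag{9}$$
where $a$ is symmetric and $|a-I|+t|\nabla a|\le C\delta$.

Put $\rho=t/(1-|x'|^2)$ and $W=\{|x'|<1,\ 0<\rho<\delta\}$. In $W$,
$$t\nabla\log\rho=e_n+O(\delta),\qquad t^2D^2\log\rho=-e_n\otimes e_n+O(\delta).$$
Norms and inner products are now those of $L^2(W,dx/t)$. Put $\tau_0=(\beta+k)/2$ and
$$[z]_\tau=\big\|\rho^{-\tau}(|z|+t|\nabla z|)\big\|.$$

**Step 2: a Carleman estimate.** We claim that, for small $\delta$,
$$[z]_\tau\le C\|\rho^{-\tau}Pz\|\qquad\text{for all }\tau\ge\tau_0\text{ and }z\in C_c^2(W),\tag{10}$$
with $C$ independent of $\tau$.

Define $b=t\,a\nabla\log\rho$, $m=t\,b\cdot\nabla\log\rho$ and $E=t\,b\cdot\nabla$. Then
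$$|b-e_n|+|m-1|+t|\nabla b|+t|\nabla m|\le C\delta,$$
and $t^2\operatorname{div}(a\nabla\log\rho)=-1+O(\delta)$. Writing $z=\rho^\tau y$, we find
$$\rho^{-\tau}Pz=P_\tau y+O(\delta)(t|\nabla y|+\tau|y|),\tag{11}$$
where
$$P_\tau y=t^2\operatorname{div}(a\nabla y)+(2\tau+1-\beta)Ey+\tau(\tau-\beta)my.$$
Let $\mathcal N^2=\|t\nabla y\|^2+\tau^2\|y\|^2$. Integration by parts gives
$$\begin{aligned}
\langle t^2\operatorname{div}(a\nabla y),Ey\rangle&=\|t\nabla'y\|^2-\|t\partial_ty\|^2+O(\delta)\mathcal N^2,\\
\langle t^2\operatorname{div}(a\nabla y),y\rangle&=-\|t\nabla y\|^2+O(\delta)\mathcal N^2,\\
|\langle my,Ey\rangle|+|\langle y,Ey\rangle|&\le C\delta\|y\|^2.
\end{aligned}$$
The first line is the Rellich identity for the field $t^2b$, whose derivative is $2t\,e_n\otimes e_n+O(\delta t)$. The second uses $\int y\,\partial_ty\,dx=0$. The third uses $|\operatorname{div}(mb)|+|\operatorname{div}b|\le C\delta/t$.

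Also $\|t\partial_ty\|^2=\|Ey\|^2+O(\delta)\mathcal N^2$. With $\theta=\frac12\min\{1,\beta\}$, we obtain
$$\langle P_\tau y,Ey+\theta y\rangle=(1-\theta)\|t\nabla'y\|^2+(2\tau-\beta-\theta)\|Ey\|^2+\theta\tau(\tau-\beta)\|y\|^2+O(\delta)\mathcal N^2.$$
Since $\tau\ge\tau_0>\beta$, the right side is at least $c\mathcal N^2$ when $\delta$ is small. As $\|Ey+\theta y\|\le C\mathcal N$, we get $\mathcal N\le C\|P_\tau y\|$. Absorbing the error in (11) and using $[z]_\tau\le C\mathcal N$ proves (10).

Estimate (10) extends to every $z\in C^2(W)$ that vanishes for $\rho\ge3\delta/4$ and has $[z]_\tau<\infty$. Indeed, multiply $z$ by a standard cutoff that vanishes for $t<\varepsilon$ and equals $1$ for $t>2\varepsilon$. The product has compact support in $W$. The commutator is bounded by $C(|z|+t|\nabla z|)\mathbf 1_{\{t<2\varepsilon\}}$, and its weighted norm tends to zero.

**Step 3: raising the exponent.** Let $z=\chi(\rho)w$, where $\chi=1$ for $\rho\le\delta/2$ and $\chi=0$ for $\rho\ge3\delta/4$. By (9),
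$$|Pz|\le C\delta(|z|+t|\nabla z|)+R,\tag{12}$$
where $R\ge0$ is supported in $\{\rho\ge\delta/2\}$ and $\|R\|<\infty$. Since $\rho\ge t$ and $\tau_0<k$, we have $[z]_{\tau_0}<\infty$.

Suppose $[z]_\tau<\infty$ for some $\tau\ge\tau_0$. Let $\omega=(\rho/(\rho+\varepsilon))^\delta$. Then $[\omega z]_{\tau+\delta}<\infty$, $\omega\le1$, and $t|\nabla\omega|+t^2|D^2\omega|\le C\delta\omega$. Hence $\omega z$ also satisfies (12), with a constant independent of $\varepsilon$ and $\tau$. Apply (10), absorb the term with the factor $\delta$, and let $\varepsilon\downarrow0$. This gives
$$[z]_{\tau+\delta}\le C\|\rho^{-\tau-\delta}R\|\le C(\delta/2)^{-\tau-\delta}\|R\|.$$
By induction, this holds along a sequence $\tau\to\infty$ with the same $C$. Therefore $z=0$ where $\rho<\delta/2$. $\square$

## 6. Proof of Theorem A

By Lemma 1 and (N), $Z(u)$ has measure zero. So $\{u=v\}$ has a density point outside $Z(u)$, and $\nabla u=\nabla v$ at that point. By (F4a), the interior $G$ of $\{u=v\}$ is nonempty.

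Suppose $G\ne\Omega$. Put $\Sigma=\Omega\cap\partial G\ne\emptyset$ and $D=\Omega\setminus\overline G$. Since $u=v$ on $\Omega\cap\overline G$, every point of $\Sigma$ also lies in $\partial D$. On $\Sigma$ we have $u=v$ and $\nabla u=\nabla v$, so (F4a) gives
$$\Sigma\subset Z(u)\cap Z(v).$$
The set $\Sigma$ disconnects $\Omega$, hence $\mathcal H^{n-1}(\Sigma)>0$. Choose $x_0\in\Sigma$ that is good for both $u$ and $v$. By (N), after multiplying both solutions by a nonzero constant and changing $f$ accordingly, we may assume $f(x_0,u(x_0))=1$.

Rescale $u,v,G,D,\Sigma$ about $x_0$ as in Lemma 2. After passing to a subsequence and rotating,
$$u_j\to|x_n|^{p'}/p',\qquad v_j\to|x\cdot e|^{p'}/p'.$$
The sets $G_j\setminus Z(u_j)$ and $D_j\setminus Z(u_j)$ partition $B_1\setminus Z(u_j)$. Both meet $B_{1/2}$, because $Z(u_j)$ has empty interior. By Proposition 4, $Z(u_j)\cap K$ is the graph of a function $\varphi_j$, with $G_j$ on one side and $D_j$ on the other. This graph is therefore $\Sigma_j\cap K$.

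Since $\nabla v_j=0$ on the graph, $e=\pm e_n$. Proposition 4 thus applies to $v_j$ as well, and it produces the same graph $\Sigma_j\cap K$. After a reflection and a further subsequence, $D_j$ lies above the graph.

Put $\beta=1/(p-1)$ and $w=u_j-v_j$. Above the graph, $w$ satisfies (2) with $|c|\le Cr_j^{p'}$. The matrix $DF$ is homogeneous of degree $p-2$, and $\beta(p-2)=1-\beta$. Hence $\bar A=d^{1-\beta}M$, where
$$M=\int_0^1DF\big((1-s)d^{-\beta}\nabla v_j+s\,d^{-\beta}\nabla u_j\big)\,ds.$$
By Proposition 4, $|M-A_0|+d|\nabla M|\to0$ uniformly. Also $w=0$ on the graph and $|\nabla w|\le Cd^\beta$, so $|w|+d|\nabla w|\le Cd^{1+\beta}$.

For large $j$, Proposition 5 applies with $k=1+\beta$. It gives $u_j=v_j$ on a nonempty open subset of $D_j$. This contradicts the definition of $G$. $\square$

## 7. Proof of Theorem B

**Lemma 6.** *Let $u\le v$ solve (1), and suppose that every point of $\{u=v\}$ is critical for $u$. Then $f(x,u(x))=0$ at every such point.*

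*Proof.* Suppose $u(0)=v(0)$ and $f(0,u(0))\ne0$. Both gradients vanish on the contact set. Replacing $(u,v)$ by $(-v,-u)$ if necessary, we may assume $\Delta_pv\le-c_0<0$ on a small ball $\overline B_{2R}\subset\Omega$. We choose $r$ small, and then $\varepsilon\ll r$. Constants are independent of both.

Put
$$\theta(y)=r^2-|y|^2,\qquad s(x,y)=\frac{|x-y|}{\varepsilon}-\theta(y),$$
and maximize
$$\Psi(x,y)=u(y)-v(x)-\frac{\varepsilon}{p'}\,s(x,y)_+^{p'}$$
over $\overline B_{2R}\times\overline B_R$. By (F3), $v$ has no local minimum at $0$. Taking $y=0$ therefore shows that the maximum is positive. Let $(x,y)$ be a maximizer, and write $\ell=|x-y|$ and $s=s(x,y)$.

**Step 1: location of the maximum.** We have
$$\frac{\varepsilon}{p'}s_+^{p'}<u(y)-v(x)\le u(y)-u(x)\le C\ell=C\varepsilon(s+\theta(y)).\tag{13}$$
Hence $\ell>0$, $s\le C$, $\ell=O(\varepsilon)$ and $v(y)-u(y)=O(\varepsilon)$. As $\varepsilon\to0$, the points $x,y$ approach the contact set, so $\nabla v(x)\to0$. The point $x$ is interior, so
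$$\nabla v(x)=qe,\qquad q=s_+^{p'-1},\qquad e=(y-x)/\ell.$$
If $s\le0$, then $x$ minimizes $v$ on $\overline B_{\varepsilon\theta(y)}(y)$ and $\nabla v(x)=0$, contrary to (F3). Thus $0<s=q^{p-1}<r^2$ for small $\varepsilon$. From $\ell=\varepsilon(s+\theta(y))>0$ we get
$$|y|^2<2r^2,\qquad \ell<2\varepsilon r^2.$$
In particular $y$ is interior, and $\nabla u(y)=q(e+2\varepsilon y)\ne0$. So $u$ is $C^2$ near $y$, and $v$ is $C^2$ near $x$.

**Step 2: a lower bound for $\ell$.** For $y'\in B_{2\varepsilon s}(y)$ we have $s(x,y')\le4s$. By maximality, the function $u(y)+\varepsilon(4s)^{p'}-u$ is nonnegative in this ball. By (F1), $|\nabla u|\le Cq$ in $B_{\varepsilon s}(y)$. If $\ell<\varepsilon s$, then (13) gives $\varepsilon sq/p'<u(y)-u(x)\le Cq\ell$. In all cases,
$$\ell\ge c\varepsilon s.\tag{14}$$

**Step 3: the second variation.** Along the line $(x+t\xi,y+t\eta)$, at $t=0$,
$$s'=\frac{e\cdot(\eta-\xi)}{\varepsilon}+2y\cdot\eta,\qquad s''\le\frac{|\eta-\xi|^2}{\varepsilon\ell}+2|\eta|^2.$$
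Maximality, (14) and the bounds of Step 1 give
$$\begin{aligned}
q^{p-2}\big(D^2u(y)\eta\cdot\eta-D^2v(x)\xi\cdot\xi\big)&\le\varepsilon(p'-1)(s')^2+\varepsilon ss''\\
&\le\frac C\varepsilon|\eta-\xi|^2+C\varepsilon r^2|\eta|^2.
\end{aligned}$$
Choose
$$\eta=DF(e+2\varepsilon y)^{1/2}e_i,\qquad \xi=(1+\varepsilon r)\,DF(e)^{1/2}e_i.$$
Then $|\eta-\xi|\le C\varepsilon r$. Summing over $i=1,\dots,n$ yields
$$\Delta_pu(y)-(1+\varepsilon r)^2\Delta_pv(x)\le C\varepsilon r^2.$$
On the other hand, (13) and the Lipschitz continuity of $f$ give
$$|\Delta_pu(y)-\Delta_pv(x)|\le C\ell\le C\varepsilon r^2.$$
Hence $2c_0\varepsilon r\le C\varepsilon r^2$, which is false for small $r$. $\square$

*Proof of Theorem B.* Suppose first that $u\le v$ are distinct solutions of the same equation (1), and that $u$ satisfies (N). By Theorem A and (F4b), every contact point is critical. By Lemma 6 and (N), there are no contact points.

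In the general case we may assume $\Lambda\ge0$. By the symmetry $(u,v)\mapsto(-v,-u)$, we may also assume that $g=\Delta_pu$ is locally Lipschitz and that $u$ satisfies (N).

Let $u(x_0)=v(x_0)$, and let $B\Subset\Omega$ be a ball centred at $x_0$. By convex minimization, solve
$$\Delta_p\tilde v=g+\Lambda(\tilde v-u)\quad\text{in }B,\qquad \tilde v-v\in W_0^{1,p}(B).$$
Weak comparison gives $u\le\tilde v\le v$. In particular $\tilde v$ is bounded, hence $C^1$ in $B$, and $\tilde v(x_0)=u(x_0)$. Both $u$ and $\tilde v$ solve (1) with $f(x,s)=g(x)+\Lambda(s-u(x))$. By the first case, $\tilde v\equiv u$.

Thus $u=v$ on $\partial B$ for every such ball $B$. The contact set is therefore both open and closed in $\Omega$. $\square$

## 8. Proof of Theorem C

Use the notation of §3, and suppose that $w=\partial_eu\ge0$ is not identically zero. If $w$ vanished on a ball, Theorem A would give $u=u(\cdot+te)$ for all small $t$ on any connected $\Omega'\Subset\Omega$ meeting that ball. This would force $w\equiv0$.

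Off $Z$ we have $|Lw|=|\partial_eg|\le C_0w$ locally. The classical strong maximum principle therefore gives $w>0$ off $Z$. It remains to show that $Z$ is empty.

Suppose $0\in Z$. For small $r$ put
$$\theta=r^2-|x|^2,\qquad \psi=q^p/p+\theta q,\qquad T=B_{2r}\cap\{0<|X|<r^2\}.$$
On $T\cap\{\psi>0\}$ we have $|X|/p'\le|X|+\theta\le2r^2$. On this set, (3) and (4) give
$$\begin{aligned}
L\psi&=(|X|+\theta)Lq+(p-1)q^{p-2}A\nabla q\cdot\nabla q+2A\nabla q\cdot\nabla\theta+qL\theta\\
&\ge c|\nabla X|^2-Cr|\nabla X|-Cr^2.
\end{aligned}$$
By (3) and (N), $|\nabla X|$ is bounded below near $0$. So $L\psi>C_0\psi$ on $T\cap\{\psi>0\}$ when $r$ is small.

Choose $\varepsilon>0$ such that $\varepsilon\psi\le w$ on the compact set $\overline B_{2r}\cap\{|X|\ge r^2\}$. On the rest of $\partial T$ we have $\psi\le0$. Wherever $\varepsilon\psi>w$ in $T$, we have $L(\varepsilon\psi-w)>0$. The maximum principle, applied on the sets $T\cap\{\varepsilon\psi-w>t\}\Subset T$ for $t>0$, gives $\varepsilon\psi\le w$ in $T$. Hence
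$$cq\le w\le q\quad\text{in }B_{r/2}.$$

In this ball, $z=w^{p-1}$ is comparable to $|X|$ and is a Lipschitz function of $X$. By Lemma 1, $z\in W^{1,2}$ and $|Z|=0$. Moreover $\partial_eX=a\nabla z$, where $a=A/((p-1)w^{p-2})$ is bounded and uniformly elliptic. Differentiating $\operatorname{div}X=g$ gives
$$\operatorname{div}(a\nabla z)=\partial_eg\in L^\infty(B_{r/2}).$$
Since $z\ge0$ and $z(0)=0$, the Harnack inequality [GT, Ch. 8] gives $|X|\le Ct^2$ on $B_t$ for small $t$. By the divergence theorem, $|\int_{B_t}g|\le Ct^{n+1}$. So $g(0)=0$, contradicting (N). $\square$

## 9. Proof of Theorem D

Write $u_i=u_{h_i}$ and $\lambda=\lambda(h_i)$. Both functions solve (1) with $f(s)=-\lambda s^{p-1}$ and $I=(0,\infty)$, and both satisfy (N).

**The eigenfunctions agree.** By [Li], the $u_i$ are locally $C^{1,\alpha'}$ up to $\Gamma$ for some $\alpha'>0$. They vanish on $\Gamma$ and have equal fluxes, so $\nabla u_1=\nabla u_2$ there.

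Choose a point of $\Gamma$ touched by an interior ball. Take it as the origin, with inner normal $e_n$. Locally $\Omega=\{d>0\}$, where $d=x_n-\varphi(x')$ and $\nabla\varphi(0)=0$. By Hopf's lemma, after multiplying both functions by one positive constant, $\nabla u_i(0)=e_n$.

As $x\to0$ in $\Omega$, the functions $z\mapsto u_i(x+d(x)z)/d(x)$ converge to $1+z_n$ in $C^1(\overline B_{1/2})$. Their $p$-Laplacians tend to zero in Lipschitz norm. By (F2), $d|D^2u_i|\to0$. Thus $w=u_1-u_2$ satisfies (2) near $0$, with
$$|\bar A-A_0|+d|\nabla\bar A|=o(1),\qquad |c|\le Cd^{p-2}=o(d^{-2}),\qquad |w|+d|\nabla w|\le Cd^{1+\alpha'}.$$
Proposition 5, with $\beta=1$ and $k=1+\alpha'$, gives $w=0$ on an open set. By Theorem A, $u_1\equiv u_2=:u$.

**The coefficients agree.** Subtracting the weak formulations gives $(h_1-h_2)u^{p-1}=0$ a.e. on $\gamma$. It remains to show that the trace of $u$ is positive a.e. on $\gamma$.

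Let $0\le\eta\in C_c^\infty(\mathbb R^n)$ with $\operatorname{supp}\eta\cap\partial\Omega\subset\gamma$. Testing with $\eta^p(u+t)^{1-p}$ and using Young's inequality gives
$$\int_\Omega\eta^p|\nabla\log(u+t)|^p\le C\int_\Omega|\nabla\eta|^p+C\int_\gamma h_1\eta^p.$$
Since $u>0$ in $\Omega$, the Poincaré and trace inequalities bound $\log(u+t)$ in $L^p_{\rm loc}(\gamma)$ as $t\downarrow0$. Hence $u>0$ a.e. on $\gamma$, and $h_1=h_2$ a.e.

**Continuity of the inverse.** Pass to a subsequence along which $h_j\to\tilde h$ weak-star and $u_{h_j}\rightharpoonup\tilde u$ in $W^{1,p}(\Omega)$. Compactness of the trace gives $\int_\gamma h_ju_{h_j}^p\to\int_\gamma\tilde h\tilde u^p$. Using $u_{\tilde h}$ as a competitor gives $\limsup\lambda(h_j)\le\lambda(\tilde h)$.

Lower semicontinuity then shows that $\lambda(h_j)\to\lambda(\tilde h)$, that $\tilde u=u_{\tilde h}$, and that the $L^p$ norms of the gradients converge. So $u_{h_j}\to u_{\tilde h}$ strongly in $W^{1,p}(\Omega)$. By Green's formula, $J_{h_j}\to J_{\tilde h}$ as distributions. Thus $\tilde h$ and $h$ have the same data, and $\tilde h=h$. $\square$
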